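\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\mf}{\mathfrak}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sothree}{\mathfrak{so}(3)}
\newcommand{\trdeg}{\operatorname{trdeg}}

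\begin{document}

\title{Not even definably Pfaffian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Noetherian functions, in any number of real variables, are definable in the Pfaffian closure of the real field. Locally there is exactly one obstruction: $\sothree$ occurs as a subquotient of the nonlinear Galois algebra of the function. On a simply connected semialgebraic domain there is exactly one more: the function and its first variations oscillate. This replaces Freitag's sufficient condition for not being Pfaffian by a necessary and sufficient condition for not being definable. We also find all sets on which the $j$-function is definable, and show that no solution of the first Painlev\'e equation is definable on any infinite set.
\end{abstract}

\maketitle

\section{Why definable?}

In applications of Khovanskii's theory \cite{Kho}, Pfaffian functions are composed and inverted, and the sets they define are projected. Speissegger's \emph{Pfaffian closure} $\mathcal P(\RR)$ of the real field \cite{Spe} is an o-minimal structure which allows all of these operations, and in which one may go on solving Pfaffian equations. In this paper \emph{definable} means definable with parameters in $\mathcal P(\RR)$, and $\CC$ is identified with $\RR^2$.

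The closest earlier results concern membership in a Pfaffian chain.
\begin{itemize}
\item Freitag \cite{Fre} proved that a nonalgebraic holomorphic solution of a strongly minimal equation of order at least two cannot have both its real and imaginary parts algebraic over a Pfaffian chain. His main example is Klein's $j$-function, which Kesting \cite{Kes} also treated for chains over $\RR_{\exp}$.
\item Freitag, Jimenez and Nagloo \cite{FJN} characterized by their binding groups the equations internal to the constants which have a generic complex Pfaffian solution.
\end{itemize}
Binyamini and Novikov \cite{BN} had doubted that $j$ is even definable from Pfaffian functions. Strong minimality cannot settle questions of that kind, because definable functions can be inverted. The system $yy''=y'$, $y'\ne0$ is strongly minimal \cite{Poi}, yet it is solved by a local inverse of $\int dz/\log z$, which is definable on a complex disc. Likewise $j$ is definable on segments of the imaginary axis \cite{Arm}.

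We use an invariant which does not depend on the choice of independent variable. Call $f\colon U\to\RR^m$, with $U\subseteq\RR^p$ open, \emph{Noetherian} if its components lie in a ring $\RR[x,\varphi_1,\dots,\varphi_N]$ of analytic functions which is closed under partial derivatives. Let $K$ be the differential field generated by $f$ over $\RR(x)$. Differentiate the general solution of the minimal equation of $f$ up to $n$ times with respect to the initial conditions, and adjoin these \emph{variations} to $K$. This gives a field $K_n$; in particular $K_1$ is obtained by solving the linearized equation. The \emph{Galois algebra} $\fg_f$ is the Lie algebra of derivations of $\bigcup K_n$ over $\RR(x)$ which commute with the $\partial/\partial x_i$. It may have infinite dimension. It \emph{involves} $\sothree$ if some closed subalgebra maps continuously onto $\sothree$. Section \ref{defs} gives the details.

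\begin{thm}\label{main}
Let $f$ be Noetherian on a connected, simply connected open set $U\subseteq\RR^p$. The following are equivalent.
\begin{enumerate}
\item $f$ is definable on some nonempty open subset of $U$.
\item $f$ is definable on every compact semialgebraic subset of $U$.
\item $\fg_f$ does not involve $\sothree$.
\item $K_1$ has a complete Pfaffian flag (Definition \ref{flag}).
\end{enumerate}
If $U$ is semialgebraic, then $f$ is definable on all of $U$ if and only if these conditions hold and $f$ does not oscillate to first order (Definition \ref{galois}).
\end{thm}

Condition (4) says that the equation of $f$ together with its linearization is already a nested Pfaffian system with rational coefficients. So, however complicated a definition of $f$ may be, the first variations are the only auxiliary functions that are needed. In one variable the theorem describes all definable functions (Corollary \ref{unary}).

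The obstruction also applies along arbitrary arcs in $\CC$. A \emph{rational geodesic} in the upper half plane $\HH$ is a curve $a|z|^2+b\operatorname{Re}z+c=0$ with $a,b,c\in\ZZ$ and $b^2>4ac$.

\begin{thm}\label{jthm}
The $j$-function is definable on $S\subseteq\HH$ if and only if $S$ is a finite union of points and of arcs of rational geodesics, each arc having its endpoints in $\HH\cup\mathbb P^1(\QQ)$.
\end{thm}

\begin{thm}\label{pthm}
Consider one of the following Painlev\'e equations: $P_I$; $P_{II}$ with parameter $0$; $P_{VI}$ with non-Picard parameters; or any of the six with general parameters in the sense of \cite{CD}. Let $f$ be a holomorphic solution on a connected domain, with $f,f'$ algebraically independent over $\CC(z)$. Then $f$ is not definable on any infinite set.
\end{thm}

The independence holds for every solution of $P_I$ \cite{Nis} and every nonzero solution of $P_{II}$ with parameter $0$ \cite{NO}. For instance, the Tracy--Widom distribution function $F_2$ is not definable on any interval, since $-(\log F_2)''$ is the square of such a solution \cite{TW}.

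The Galois algebra is a version of the objects introduced by Umemura \cite{Ume} and Malgrange \cite{Mal}. The idea that towers of codimension one foliations constrain these objects comes from Casale's work on irreducibility \cite{Cas}. The link with definability is the theorem of the complement of Lion and Speissegger \cite{LS2}. Rational geodesics appear as the real bialgebraic curves of $j$ in work of Tamiozzo \cite{Tam}.

\section{Leaves, forms and variations}\label{defs}

\subsection{The Pfaffian closure}

\begin{defn}
A leaf $V$ of a codimension one distribution $d$ on a manifold $M$ is \emph{Rolle} if it is a closed submanifold and every $C^1$ curve in $M$ with both endpoints on $V$ is somewhere tangent to $d$. A \emph{nested Rolle leaf} consists of a semialgebraic $C^2$ manifold $M\subseteq\RR^n$, semialgebraic $C^1$ distributions $TM=d_0\supset\dots\supset d_l$, each of codimension one in the preceding one, and manifolds $M=V_0\supset\dots\supset V_l$, where $V_i$ is a Rolle leaf of $d_i$ restricted to $V_{i-1}$.
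\end{defn}

\begin{fact}\label{pf}
\begin{enumerate}
\item[(a)] $\mathcal P(\RR)$ is o-minimal \cite{Spe} and has analytic cell decomposition \cite{LS1}.
\item[(b)] Every leaf of a nowhere vanishing, integrable, definable analytic $1$-form on an analytic cell is Rolle \cite{Hae,MR}, and hence definable \cite{Spe}.
\item[(c)] Every definable set is a finite union of coordinate projections of sets $A\cap V_l$, where $A$ is semialgebraic and $V_l$ is the last term of a nested Rolle leaf \cite[Main Theorem and Corollary 1]{LS2}.
\end{enumerate}
\end{fact}

By (b), the exponential is definable, and so are the primitives of a closed definable analytic $1$-form on an open analytic cell. As usual, \emph{Nash} means semialgebraic and analytic.

\begin{rem}\label{tangent}
Let $C\subseteq M$ be a Nash manifold. A Nash vector field on $C$ with values in $d_i$ extends locally to a $C^1$ section of $d_i$, and this section is tangent to $V_i$. So its integral curves starting in $V_i$ stay in $V_i$ for small time, and the bracket of two such fields lies in $d_i$ at the points of $C\cap V_i$.
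\end{rem}

\subsection{Full fields}\label{full}

Let $k$ be $\RR$ or $\CC$. Our differential fields $F$ contain $k(x)=k(x_1,\dots,x_p)$, carry commuting derivations $\partial_i$ extending $\partial/\partial x_i$, and have field of constants $k$. Let $\Omega_F$ be the space of K\"ahler differentials of $F$ over $k$, and let $N(F)$ be the subspace of forms which vanish on all the $\partial_i$. It is spanned by the forms
\[
\delta u=du-\sum_i(\partial_iu)\,dx_i\qquad(u\in F),
\]
and has dimension $\trdeg(F/k(x))$. For $F\subseteq F'$ we regard $F'\otimes_FN(F)$ as a subspace of $N(F')$.

The Lie derivatives $L_i$ along the $\partial_i$ commute and preserve $N(F)$. There they satisfy $L_i\omega=\iota_{\partial_i}d\omega$ and $L_i\delta u=\delta\partial_iu$. Let $H(F)\subseteq N(F)$ be their common kernel, the $k$-space of \emph{horizontal} forms. As for any differential module, $F\otimes_kH(F)\to N(F)$ is injective, and every $F$-subspace of the image which is stable under the $L_i$ has the form $F\otimes V$ with $V\subseteq H(F)$.

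\begin{defn}\label{flag}
The field $F$ is \emph{full} if $N(F)=F\otimes H(F)$. A subspace $W\subseteq N(F)$ is \emph{integrable} if $dW\subseteq W\wedge\Omega_F$. A \emph{Pfaffian flag} is a chain $N_1\subset\dots\subset N_r$ of integrable subspaces of $N(F)$ with $\dim N_i=i$. It is \emph{complete} if $N_r=N(F)$.
\end{defn}

Integrable subspaces are stable under the $L_i$, by the formula $L_i\omega=\iota_{\partial_i}d\omega$.

Suppose that $F$ is full. Let $\fg(F)$ be the Lie algebra of derivations of $F$ over $k(x)$ which commute with the $\partial_i$. A derivation over $k(x)$ is an $F$-linear functional on $N(F)$, and it commutes with the $\partial_i$ exactly when its values on $H(F)$ are constants. Thus $\fg(F)=H(F)^*$. We give this dual its linearly compact topology, whose open subspaces are the annihilators $V^\perp$ of the finite dimensional $V\subseteq H(F)$. Continuous linear maps of such spaces have closed image and are open onto it.

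If $\omega\in H(F)$, then $d\omega$ is a horizontal element of $\bigwedge^2N(F)$. Hence
\begin{equation}\label{mc}
d\omega\in\textstyle\bigwedge^2_kH(F),\qquad d\omega(\xi,\eta)=-\omega([\xi,\eta])\quad\text{for }\xi,\eta\in\fg(F).
\end{equation}
So the bracket is continuous, and for finite dimensional $V$, the space $V^\perp$ is a subalgebra if and only if $F\otimes V$ is integrable. Also, an inclusion $F\subseteq F'$ of full fields induces a continuous surjective homomorphism $\fg(F')\to\fg(F)$.

\begin{defn}
A \emph{chain} in a linearly compact Lie algebra $\fg$ is a finite descending sequence of open subalgebras, starting at $\fg$, each of codimension one in the preceding one. We call $\fg$ \emph{triangular} if every open subspace contains the last term of some chain.
\end{defn}

Taking intersections and images shows that closed subalgebras and continuous quotients of triangular algebras are triangular. Since $\sothree$ has no subalgebra of dimension two, a real triangular algebra does not involve $\sothree$.

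\subsection{The Galois algebra}

Let $f$ be Noetherian on a connected, simply connected open $U\subseteq k^p$. Let $R$ be the $k[x]$-algebra generated by the components of $f$ and all their derivatives. Its fraction field $K$ is a subfield of $k(x,\varphi)$, so it is finitely generated. Choose a transcendence basis $y=(y_1,\dots,y_q)$ of $K/k(x)$ in $R$. A \emph{general solution} is a $k[x]$-algebra homomorphism
\[
\tau\colon R\to\mathcal O(U)[[c_1,\dots,c_q]],\qquad\tau(u)=\sum_\alpha u_\alpha c^\alpha,
\]
which commutes with the $\partial_i$, satisfies $u_0=u$, and for which the matrix $J=\partial_c\tau(y)|_{c=0}$ has $\det J\not\equiv0$.

General solutions exist. The equations $\partial_i\varphi=P_i(x,\varphi)$ define polynomial vector fields which are tangent to the Zariski closure $X$ of the graph of $\varphi$, and commute on $X$. Choose $a\in U$ such that at $(a,\varphi(a))$ the variety $X$ is smooth and $(x,y)\colon X\to k^{p+q}$ is a submersion. By the Frobenius theorem there is, near $a$, an analytic family of solutions $\Phi(x,c)$ lying in $X$, with $\Phi(x,0)=\varphi(x)$, on which $y$ takes the value $y(a)+c$ at $x=a$. For $\alpha\neq0$, the Taylor coefficient $\Phi_\alpha(x)$ satisfies an inhomogeneous linear system whose coefficients are polynomials in $x$ and the $\Phi_\beta$ with $|\beta|<|\alpha|$. By induction it continues analytically to $U$. Substituting $\Phi$ for $\varphi$ gives $\tau$.

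Let $R_n$ be the algebra generated by the $u_\alpha$ with $u\in R$ and $|\alpha|\le n$. Let $K_n$ be its fraction field, and put $\widehat K=\bigcup K_n$. These are differential fields, and $\tau$ extends to a homomorphism $K\to\widehat K[[c]]$.

\begin{lem}\label{hull}
\begin{enumerate}
\item[(a)] $\widehat K$ is full. In any differential field $\MM\supseteq\widehat K$, it is the least full subfield containing $K$.
\item[(b)] There is an isomorphism $\xi\mapsto-v_\xi$ from $\fg(\widehat K)$ onto a closed transitive Lie algebra of formal vector fields in $c$, such that $\xi$ kills $K_n$ if and only if the $n$-jet of $v_\xi$ is zero. The $n$-jets of the $v_\xi$ form a space of dimension $\trdeg(K_n/k(x))$.
\item[(c)] $K_1=K(J)$, and $K_1$ is algebraically closed in $\widehat K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\delta$ act on series coefficientwise, and define $\theta\in N(\widehat K)[[c]]^q$ by $\delta\tau(y)=\partial_c\tau(y)\,\theta$. Then
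\begin{equation}\label{theta}
\delta\tau(u)=\sum_j\partial_{c_j}\tau(u)\,\theta^j\qquad(u\in K),
\end{equation}
because both sides are derivations along $\tau$ which agree on $k(x,y)$, and $K$ is algebraic over that field. Apply $L_i$ to the definition of $\theta$ and compare with \eqref{theta} for $u=\partial_iy$. This gives $L_i\theta=0$. By \eqref{theta} the coefficients of $\theta$ span $N(\widehat K)$. So $\widehat K$ is full, and these coefficients span $H(\widehat K)$ over $k$.

Suppose that $F\subseteq\MM$ is full and contains $K_n$. The forms $\theta^j(0)$ are independent, as $\delta y=J\theta(0)$. Fix $j$, and choose a $k$-linear functional $\lambda$ on $H(\MM)$ which is $1$ on $\theta^j(0)$ and $0$ on the other $\theta^l(0)$. Its $\MM$-linear extension maps $N(F)=F\otimes H(F)$ into $F$. Apply it to the coefficient of $c^\alpha$ in \eqref{theta}, where $|\alpha|=n$. The left side gives an element of $F$. The right side gives $(\alpha_j+1)u_{\alpha+e_j}$ plus an element of $K_n$. Hence $K_{n+1}\subseteq F$.

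(b) Put $v_\xi=\sum_j\theta^j(\xi)\,\partial_{c_j}$. This map is continuous and injective, and the values $v_\xi(0)$ fill $k^q$. By \eqref{theta}, $\xi(\tau(u))=v_\xi(\tau(u))$, where $\xi$ acts on coefficients. It follows that $v_{[\xi,\eta]}=-[v_\xi,v_\eta]$. Since $J$ is invertible, it also follows that $\xi$ kills $K_n$ exactly when the $n$-jet of $v_\xi$ vanishes. These $\xi$ form the space $V^\perp$, where $\widehat K\otimes V=\widehat K\otimes N(K_n)$, and this gives the dimension.

(c) Apply $\tau$ to the minimal polynomial of $u\in K$ over $k(x,y)$. For $|\alpha|=n\ge1$ we find that
\[
u_\alpha-\sum_j\frac{\partial u}{\partial y_j}\,(y_j)_\alpha\in K_{n-1},
\]
and that this difference is zero if $n=1$. So $K_n$ is generated over $K_{n-1}$ by the $y_\alpha$ with $|\alpha|=n$. With $B_i=\partial(\partial_iy)/\partial y$ we also get $\partial_iJ=B_iJ$ and $\partial_iy_\alpha-B_iy_\alpha\in K_{n-1}^q$. Hence $\partial_i(J^{-1}y_\alpha)\in K_{n-1}^q$ for $n\ge2$. Thus $\widehat K$ arises from $K_1$ by successively adjoining primitives. An algebraic primitive differs from its normalized trace by a constant, so it already lies in the field. Therefore $\widehat K/K_1$ is purely transcendental.
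\end{proof}

\begin{defn}\label{galois}
The \emph{Galois algebra} of $f$ is $\fg_f=\fg(\widehat K)$. When $k=\RR$, we say that $f$ \emph{does not oscillate to first order} if $w^{-1}(A)\subseteq U$ has finitely many connected components for every finite tuple $w$ from $R_1$ and every semialgebraic set $A$.
\end{defn}

By Lemma \ref{hull}(a), $\fg_f$ depends only on $K$, and is unchanged when $U$ is shrunk. Theorem \ref{main} will be proved for every choice of $\tau$.

\section{Not definable}

\subsection{Definable functions are triangular}

A \emph{generic type} $\fp$ is an ultrafilter of definable subsets of $\RR^p$, all with nonempty interior. The open analytic cells in $\fp$ form a basis of it. Let $\DD$ be the real closed field of germs of definable functions at $\fp$. It is a differential subfield of the direct limit $\MM$ of the fraction fields of $\mathcal O(C)$, taken over these cells $C$. Both fields have constants $\RR$.

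\begin{prop}\label{tri}
The field $\DD$ is full and $\fg(\DD)$ is triangular. Every finite tuple from $\DD$ generates a differential field of finite transcendence degree.
\end{prop}

\begin{proof}
Let $f$ be a finite tuple from $\DD$, represented by an analytic map on a cell. We first find a Pfaffian flag in $N(\DD)$ whose last term contains $\delta f$.

By Fact \ref{pf}(c) and definable choice, there are a set $A\cap V_l$ which projects into the graph of $f$, and a germ of a definable map $w=(x,f,\dots)$ with values in $A\cap V_l$. Choose a semialgebraic $C\subseteq A\cap M$ of least dimension with $w^{-1}(C)\in\fp$. By cell decomposition and minimality, we may assume that $C$ is a Nash cell and that each $e_i=TC\cap d_i$ is a Nash distribution of constant rank. The zero set of a nonzero Nash function on $C$ has smaller dimension. So composition with $w$ embeds the fraction field $Q$ of the Nash functions on $C$ into $\DD$.

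By Remark \ref{tangent}, the bracket of two Nash sections of $e_i$ lies in $e_i$ along $w$, and hence everywhere. Identify $\Omega_Q$ with the $1$-forms on $C$ with coefficients in $Q$, and let $N_i\subseteq\Omega_\DD$ be the $\DD$-span of the forms annihilating $e_i$. Then $N_i$ is integrable, $N_0=0$ and $\dim N_i/N_{i-1}\le1$. Moreover $N_i\subseteq N(\DD)$, since $w$ is tangent to $e_l$. After repetitions are dropped, this is a Pfaffian flag.

As $x$ and $f$ are coordinates of $w$, the forms $\delta f$ lie in $\DD\otimes\Omega_Q$. The integral curve through $w(x)$ of a Nash section of $e_l$ stays in $A\cap V_l$ for small time, so it projects into the graph of $f$. Thus the forms $\delta f$ annihilate $e_l$ along $w$. That is, they lie in $N_l$.

The space $N_l$ is stable under the Lie derivatives, so it contains every $\delta\partial^\beta f$. This proves the last assertion.

Next we show that each $N_i$ has a horizontal basis. Suppose that $h_1,\dots,h_s$ is one for $N_{i-1}$, and let $\omega\in N_i\setminus N_{i-1}$. Write $L_j\omega\equiv a_j\omega$ modulo $N_{i-1}$. Since the $L_j$ commute, $\sum a_jdx_j$ is closed as a form on $\RR^p$, and has a primitive $a\in\DD$. After replacing $\omega$ by $e^{-a}\omega$ we have $L_j\omega=\sum_tb_{jt}h_t$. Each $\sum_jb_{jt}dx_j$ likewise has a primitive $b_t\in\DD$, and $\omega-\sum b_th_t$ is horizontal.

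Since $f$ was arbitrary, $\DD$ is full. Any finite dimensional $V\subseteq H(\DD)$ lies in the span of $\delta f$ for some tuple $f$. The annihilators of the corresponding spaces $N_i\cap H(\DD)$ form a chain which ends inside $V^\perp$.
\end{proof}

\begin{cor}\label{nec}
Let $f$ and $U$ be as in Theorem \ref{main}. If $f$ is definable on a nonempty open set, then $\fg_f$ is triangular. If $f$ is definable on $U$, then so is every element of every $R_n$.
\end{cor}

\begin{proof}
Let $\fp$ be a generic type containing a set on which $f$ is definable. Then $K\subseteq\DD$, so $\widehat K\subseteq\DD$ by Lemma \ref{hull}(a). Hence $\fg_f$ is a quotient of $\fg(\DD)$.

Suppose that $f$ is definable on $U$, and let $u\in R_n$. We have just seen that every generic type containing $U$ contains a cell on which $u$ is definable. By compactness, finitely many of these cells cover a dense subset of $U$. As $u$ is continuous, it is definable.
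\end{proof}

We now turn to holomorphic functions of one variable. A differentially algebraic one is Noetherian off a discrete set. On a connected domain it therefore has a well defined complex Galois algebra, up to isomorphism.

\begin{thm}\label{arcs}
Let $h$ and $f$ be holomorphic on a connected open subset of $\CC$. Suppose that $f$ is differentially algebraic, and algebraic over the differential field $\CC(z)\langle h\rangle$. If $\fg_f$ is not triangular, then $h$ is not definable on any infinite set.
\end{thm}

\begin{proof}
Otherwise $h$ is definable on a nonconstant definable analytic arc $z(t)$, $|t|<1$, which we may take inside a disc where $f$ is Noetherian. Let $\fp$ be the type $t\to0^+$, and give $F=\DD[i]$ and $\MM[i]$ the derivation $d/dz=z'(t)^{-1}d/dt$. The equations $\iota_\partial\omega=0$ and $\iota_\partial d\omega=0$ are unaffected when $\partial$ is rescaled. So $F$ is a full extension of $\CC(z)$ with $H(F)=H(\DD)\otimes\CC$. By \eqref{mc}, $\fg(F)\cong\fg(\DD)\otimes\CC$, which is triangular.

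Composition with $z(t)$ embeds the field $\widehat K$ of $f$ into $\MM[i]$. The field $F$ is algebraically closed and contains $h$, so it contains $K$. By Lemma \ref{hull}(a) it contains $\widehat K$. We obtain a continuous surjection
\begin{equation}\label{surj}
\fg(\DD)\otimes\CC\longrightarrow\fg_f,
\end{equation}
and so $\fg_f$ is triangular.
\end{proof}

\subsection{The $j$-function is definable only along rational geodesics}

Take $f=j$, on a disc where $j'\neq0$. The functions $j,j',j''$ are algebraically independent over $\CC(z)$ \cite{Mah}, and the third order equation of $j$ is also satisfied by $j(\gamma z)$ for $\gamma\in\mathrm{PSL}_2(\CC)$. Expanding $j(\gamma z)$ at $\gamma=1$ gives a general solution with coefficients in $K$. Here $\det J$ is, up to a nonzero constant, the Wronskian of $j',zj',z^2j'$. So $\widehat K=K$. The algebra $\fg_j$ consists of the derivations $j\mapsto a(z)j'$ with $a$ a polynomial of degree at most two, and is isomorphic to $\mf{sl}_2(\CC)$. This algebra is triangular over $\CC$, but not over $\RR$.

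\begin{proof}[Proof of Theorem \ref{jthm}]
Suppose that $j$ is definable on a nonconstant definable analytic arc $z(t)$, and use the notation of the last proof. Let $\mf s$ be the image of $\fg(\DD)$ under \eqref{surj}. It is a real triangular subalgebra with $\mf s+i\mf s=\mf{sl}_2(\CC)$. It is proper, because $\mf{sl}_2(\CC)$ contains $\mf{su}(2)\cong\sothree$. The complex ideal $\mf s\cap i\mf s$ is therefore zero, and $\dim_\RR\mf s=3$.

Dually, the real and imaginary parts of the elements of $H(K)$ span a subspace of $H(\DD)$ of dimension three. Its complexification contains $H(K)$, and so equals it. Thus $H(K)$ is stable under complex conjugation in $F$. The differentials of the elements of $K$ and of its conjugate field all lie in the $F$-span of $H(K)$, $dz$ and $d\bar z$. Put $z_1=z(t)$ and $z_2=-\overline{z(t)}$. Since $\overline{j(z)}=j(-\bar z)$, we obtain
\[
\trdeg_\CC\CC\bigl(z_\nu,\,j(z_\nu),\,j'(z_\nu),\,j''(z_\nu):\nu=1,2\bigr)\le5.
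\]
The Ax--Schanuel theorem of Pila and Tsimerman \cite{PT} says that for nonconstant $z_1,z_2$ this degree is at least $7$, unless $z_2=\gamma z_1$ for some $\gamma\in\mathrm{GL}_2^+(\QQ)$. So $-\bar z=\gamma z$ along the arc. Clearing denominators and taking real parts gives the equation of a rational geodesic.

Now let $j$ be definable on $S$. Then $S$ contains no horizontal segment, so it has empty interior. By cell decomposition it is a finite union of points and arcs of rational geodesics. If a rational geodesic has irrational endpoints, it is invariant under a hyperbolic element of $\mathrm{SL}_2(\ZZ)$, so $j$ is periodic and nonconstant along it. By o-minimality, no arc of $S$ reaches such an endpoint.

Conversely, take an arc as in the statement, and write $z$ on it as a M\"obius function of a real parameter $t$. On the arc $-\bar z=(bz+2c)/(2az+b)$. So $j$ and $\bar j$ satisfy a modular equation, and the values of $j$ lie on a real algebraic curve. The $q$-expansion shows that $j$ is definable on the arc in the o-minimal structure $\RR_{\mathrm{an},\exp}$. Hence the arc splits into finitely many points and intervals, on each of which $j\ne0,1728$ and $j=\psi(u)$, where $\psi$ is Nash and $u\in\{\operatorname{Re}j,\operatorname{Im}j\}$ has nonvanishing derivative. The Schwarzian derivative $\{z,j\}$ is rational in $j$, so $\sigma(u)=\{t,u\}=\{z,u\}$ is a real Nash function. With primes denoting $d/du$, the function $r=t''/t'$ solves $r'=r^2/2+\sigma(u)$. By Fact \ref{pf}(b), $r$ is definable, and so are $t'$ and $t$. Inverting $t(u)$ defines $j$ on the interval.
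\end{proof}

\subsection{Painlev\'e transcendents aren't definable anywhere}

\begin{proof}[Proof of Theorem \ref{pthm}]
Write the equation as a Hamiltonian system in $y=(y_1,y_2)$, so that $K=\CC(z,y_1,y_2)$. Let $G_n$ be the connected algebraic group of $n$-jets of area preserving maps of $(\CC^2,0)$. The system prolongs to the bundle $E_n=\CC^3\times G_n$ of area preserving transverse frames of order $n$.

In the four cases of the theorem, the Malgrange pseudogroup consists transversally of all area preserving transformations. See \cite[Th\'eor\`eme 2.1]{Cas}, \cite{CW}, \cite{CL} and \cite[Th\'eor\`eme 5.13]{CD} respectively. This pseudogroup preserves all rational differential invariants of the system. So for every $n$, the prolonged system has no nonconstant rational first integral on $E_n$.

Work on a small disc about a point $a$, and let $\tau$ come from the solution $Y(z,c)$ with $Y(a,c)=y(a)+c$. Since $\det\partial_cY=1$, every $v_\xi$ has divergence zero. The $n$-jet of $Y(z,\cdot)-y(z)$ is a point $\gamma\in G_n(K_n)$ which generates $K_n$ over $K$, and $\gamma'\gamma^{-1}$ is defined over $K$. So $K_n/K$ is a Picard--Vessiot extension, whose group $G\subseteq G_n$ acts on $\gamma$ from the right. The coset $\gamma G$ is defined over $K$, that is, it is a rational map $s$ from $\CC^3$ to $G_n/G$. The rational map $E_n\to G_n/G$ given by $(b,e)\mapsto e^{-1}s(b)$ is dominant, and constant along the prolonged system. Hence $G=G_n$.

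Thus $\trdeg(K_n/\CC(z))=2+\dim G_n$, which is the dimension of the space of $n$-jets of divergence free vector fields. By Lemma \ref{hull}(b), $\fg_f$ is the algebra of all formal divergence free vector fields in two variables. This algebra is simple. An open subalgebra of codimension one would therefore embed it in the formal vector fields in one variable, by the realization theorem of \cite{GS}. Commuting vector fields in one variable are proportional, whereas $\partial_{c_1}$ and $\partial_{c_2}$ are not. So $\fg_f$ is not triangular, and Theorem \ref{arcs} applies.
\end{proof}

\section{There are no other obstructions}

In this section $k=\RR$.

\subsection{Lie algebras without $\sothree$}

The only finite dimensional real simple Lie algebra not containing $\sothree$ is $\mf{sl}_2(\RR)$. Indeed, in a Cartan decomposition of such an algebra the compact part is abelian. It acts faithfully and irreducibly on the complement, which therefore has dimension at most two. Every nonzero finite dimensional algebra not involving $\sothree$ thus has a quotient $\RR$ or $\mf{sl}_2(\RR)$, and so a subalgebra of codimension one. By induction it has a chain ending at $0$.

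In infinite dimension we use the real form of Cartan's classification \cite{MT,Shn}.

\begin{fact}\label{cartan}
Let $\fg$ be an infinite dimensional real linearly compact Lie algebra, and $\fm$ an open maximal subalgebra which contains no nonzero ideal. Then either $\fg$ is the algebra of formal vector fields on $\RR$ and $\fm$ has codimension one, or $\fg$ contains one of the following algebras of formal vector fields: all holomorphic fields on $\CC$; the real or complex divergence free or Hamiltonian fields in dimension at least two; the real or complex contact fields in dimension at least three.
\end{fact}

Each algebra in this list contains $\sothree$. The complex ones contain $\mf{sl}_2(\CC)$. The real divergence free and Hamiltonian ones contain the rotations of $S^2$, written in Darboux coordinates. The real contact algebra contains $\mf{su}(n+1)$, acting on $S^{2n+1}$.

\begin{lem}\label{lie}
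Let $\fg$ be a real linearly compact Lie algebra not involving $\sothree$, and $\fh$ an open subalgebra. Then $\fg$ has a chain ending at
\[
\fh^{(1)}=\{\xi\in\fh:[\xi,\fg]\subseteq\fh\}.
\]
\end{lem}

\begin{proof}
The subspace $\fh^{(1)}$ is an open ideal of $\fh$. By the finite dimensional case, it suffices to find a chain ending between $\fh^{(1)}$ and $\fh$. We use induction on the codimension of $\fh$, and may assume $\fh\ne\fg$. Let $\fm\supseteq\fh$ be a maximal subalgebra. We claim that some chain ends at a subalgebra $\fg_1$ with $\fh^{(1)}\subseteq\fg_1\subseteq\fm$.

If $\fm$ has codimension one, take $\fg_1=\fm$. Otherwise let $\fg_1$ be the largest ideal of $\fg$ contained in $\fm$, which is closed. By Fact \ref{cartan}, $\fg/\fg_1$ has finite dimension, so some chain ends at $\fg_1$. As $\fh^{(1)}\subseteq\fm^{(1)}$, it remains to show that $\fm^{(1)}\subseteq\fg_1$. For this we may assume $\fg_1=0$.

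If $\fg$ is simple, then $\fg=\mf{sl}_2(\RR)$ and $\dim\fm\le1$, so $\fm^{(1)}\ne0$ would make $\fm$ a nonzero ideal. If $\fg$ is not simple, it has commuting nonzero ideals $\mf a,\mf a'$: take an abelian ideal twice, or two simple factors. Then $\fg=\fm+\mf a=\fm+\mf a'$. Hence $\fm\cap\mf a$ is an ideal of $\fg$, and is zero. So $\fm^{(1)}$ commutes with $\mf a$. It is therefore an ideal of $\fg$, and is zero too. This proves the claim.

The codimension of $\fh\cap\fg_1$ in $\fg_1$ is at most that of $\fh$ in $\fm$. The subalgebra $(\fh\cap\fg_1)^{(1)}$, computed in $\fg_1$, contains $\fh^{(1)}$. Apply the induction hypothesis to $\fg_1$.
\end{proof}

\begin{prop}\label{descent}
If $\fg_f$ does not involve $\sothree$, then $K_1$ has a complete Pfaffian flag.
\end{prop}

\begin{proof}
Let $\fh\subseteq\fg_f$ consist of the derivations which kill $K$. By Lemma \ref{hull}(b), $\fh$ is the isotropy subalgebra of a transitive algebra of vector fields. So $\fh^{(1)}$ consists of the $\xi$ for which $v_\xi$ has zero $1$-jet, that is, of the derivations which kill $K_1$. The annihilators of the chain in Lemma \ref{lie} give a Pfaffian flag
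\[
W_1\subset\dots\subset W_r=\widehat K\otimes N(K_1).
\]
We show that it is defined over $K_1$.

Take a basis $\delta u_1,\dots,\delta u_r$ of $N(K_1)$, and let $\xi\in\fh^{(1)}$. The Lie derivative $L_\xi$ kills this basis. It also preserves $W_i$, since $W_i$ is integrable and vanishes on $\xi$. Consider a vector of the reduced echelon basis of $W_i$. Its image under $L_\xi$ lies in $W_i$ and has all pivot coordinates zero, so it is zero. Thus every coordinate $b$ of the vector is killed by all of $\fh^{(1)}$. Hence $\delta b\in W_r$, which means that $b$ is algebraic over $K_1$. By Lemma \ref{hull}(c), $b\in K_1$.
\end{proof}

\subsection{Integrating a flag}

The next lemma is the finiteness argument of Khovanskii \cite{Kho} and Moussu and Roche \cite{MR}, carried out inside a manifold which is not yet known to be definable.

\begin{lem}\label{kho}
Let $d^*$ be a Nash distribution on an open semialgebraic set $O\subseteq\RR^n$, and let $\Gamma$ be an integral manifold of $d^*$ which is a closed submanifold of $O$. Suppose that $\Gamma\cap A$ has finitely many connected components for every semialgebraic $A$. Then the same is true for every definable $A$.
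\end{lem}

\begin{proof}
The hypotheses pass to $\Gamma\times\RR^s$, because a cell in $\RR^{n+s}$ is a trivial bundle with connected fibers over its projection to $\RR^n$. By Fact \ref{pf}(c), it is therefore enough to take a nested Rolle leaf and a semialgebraic $A\subseteq O\cap M$, and to show that $T_i(A)=\Gamma\cap A\cap V_i$ has finitely many components. We use induction on $i$, and then on $\dim A$. The case $i=0$ is the hypothesis. For $i>0$ we may assume that $A$ is a Nash cell on which
\[
e=TA\cap d^*\cap d_i\qquad\text{and}\qquad e'=TA\cap d^*\cap d_{i-1}
\]
are Nash of constant rank. As in Remark \ref{tangent}, $T_i(A)$ is locally invariant under the flows of Nash sections of $e$, and $T_{i-1}(A)$ under those of $e'$.

Suppose that $e\ne0$. Identify $A$ with a Euclidean space by a Nash diffeomorphism, and choose $b$ so that the differential of $\rho(z)=|z-b|^2$ does not vanish identically on $e$. The set $A'$ of points where it vanishes on $e$ has smaller dimension than $A$. Each component of $T_i(A)$ is closed in $A$, so $\rho$ attains a minimum on it, necessarily at a point of $A'$. So $T_i(A)$ has no more components than $T_i(A')$.

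Suppose that $e=0$, so that $e'$ has rank at most one. Near each of its points, $T_{i-1}(A)$ is cut out in $A$ by $C^1$ functions whose differentials at that point have common kernel $e'$. So it lies locally in a manifold of dimension $\operatorname{rank}e'$, and by invariance it is an integral manifold of $e'$. Each of its finitely many components is a point, or a curve in $V_{i-1}$ which is nowhere tangent to $d_i$. By the Rolle property, each meets $V_i$ at most once.
\end{proof}

\begin{prop}\label{integrate}
Suppose that $U$ is semialgebraic, that $K_1$ has a complete Pfaffian flag, and that $f$ does not oscillate to first order. Then $f$ is definable on $U$.
\end{prop}

\begin{proof}
Choose a tuple $w=(x,f,\dots)$ from $R_1$ which generates $K_1$, and let $X\subseteq\RR^n$ be the Zariski closure of $w(U)$. A basis $\omega_1,\dots,\omega_r$ adapted to the flag consists of rational forms on $X$, and $\dim X=p+r$. There is a polynomial $s$ with $s(w)\not\equiv0$ such that:
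\begin{itemize}
\item $Z=X\cap\{s\ne0\}$ is smooth, and the $\omega_i$ are regular and independent on $Z$;
\item $d\omega_i=\sum_{j\le i}\omega_j\wedge\eta_{ij}$, with the $\eta_{ij}$ regular on $Z$;
\item $\partial_jw=v_j(w)$, for rational vector fields $v_j$ on $\RR^n$ which lift $\partial/\partial x_j$ and are regular where $s\ne0$.
\end{itemize}
Put $O=(U\times\RR^{n-p})\cap\{s\ne0\}$ and $\Gamma=w(U)\cap O$. Then $\Gamma$ is dense in $w(U)$, the $\omega_i$ vanish on its tangent spaces, and Lemma \ref{kho} applies to it, with $d^*$ spanned by the $v_j$.

We claim that for every definable $D\subseteq Z$, the set $\Gamma\cap D$ lies in a definable set of dimension at most $p$. We use induction on $\dim D$, and may assume that $D$ is an analytic cell of dimension greater than $p$. Then some $\omega_i$ has nonzero restriction to $D$. Take the first such $i$. The restriction is integrable, because the earlier forms restrict to zero. Its zero set has smaller dimension than $D$, so after decomposing further we may assume that it vanishes nowhere.

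By Lemma \ref{kho}, $\Gamma\cap D$ has finitely many components. It is locally an analytic set, so two points of one component are joined in it by a piecewise $C^1$ path. The form $\omega_i$ vanishes along such a path. Hence $\Gamma\cap D$ lies in finitely many leaves of $\omega_i|_D$. These are definable by Fact \ref{pf}(b), and have smaller dimension than $D$. The claim follows.

Taking $D=Z$ and passing to closures, we see that the graph $w(U)$ lies in a definable set of dimension $p$. Over each open cell of a suitable decomposition of $U$, that set is a finite union of disjoint graphs of continuous definable maps. By continuity, $w$ agrees with one of them. So $w$ is definable on a dense subset of $U$, and hence on $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Corollary \ref{nec} gives (1)$\Rightarrow$(3), and Proposition \ref{descent} gives (3)$\Rightarrow$(4). Assume (4), and let $B$ be an open ball with closure in $U$. Relatively compact semianalytic sets have finitely many components, so $f|_B$ does not oscillate to first order. By Proposition \ref{integrate}, $f|_B$ is definable. This gives (2), which clearly implies (1).

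In the last assertion, sufficiency is Proposition \ref{integrate}. Necessity follows from Corollary \ref{nec} and o-minimality.
\end{proof}

\subsection{Singular points}

\begin{cor}\label{unary}
A function $f\colon\RR\to\RR$ is definable if and only if $\RR$ splits into finitely many points and open intervals such that, on each interval, $f$ is Noetherian, $\fg_f$ does not involve $\sothree$, and $f$ does not oscillate to first order.
\end{cor}

\begin{proof}
By Theorem \ref{main}, it suffices to show that a definable $f$ is piecewise Noetherian. At each generic type, the differential field generated by $f$ has finite transcendence degree by Proposition \ref{tri}, and so is finitely generated as a field. Its generators, together with the inverse of a common denominator of their derivatives, show that $f$ is Noetherian on an interval in the type. By compactness, finitely many such intervals cover all but finitely many points.
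\end{proof}

The variations cannot be left out of the oscillation condition. Nor can ``Noetherian'' be weakened to ``analytic and differentially algebraic'' in the implication (1)$\Rightarrow$(2). One example shows both.

\begin{exam}
Let $f(x)=\sum_{n\ge1}x^n/(n^2+1)$ on $(-1,1)$, and put $\vartheta=x\,d/dx$. Then $(\vartheta^2+1)f=x/(1-x)$. So $f$ is Noetherian on $(0,1)$, and by variation of constants it is definable on each compact subinterval. It is transcendental, because $\vartheta f\sim-\log(1-x)$ as $x\to1$. Hence it has a nonzero first variation, which solves $(\vartheta^2+1)u=0$. This is a linear combination of $\cos\log x$ and $\sin\log x$, with infinitely many zeros near $0$. So $f$ is not definable on any interval $(0,\varepsilon)$, although it is analytic at $0$.
\end{exam}

In several variables, our proof of the global assertion needs a semialgebraic domain, in order that $\Gamma$ be closed in Lemma \ref{kho}. We do not know whether this is necessary.

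\begin{question}
Does the last assertion of Theorem \ref{main} hold whenever $U$ is a definable open cell?
\end{question}

\end{document}
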